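\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\bit}{bit}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\Pcut}{P_{T\text{-cut}}^{\uparrow}}
\newcommand{\Pjoin}{P_{T\text{-join}}^{\uparrow}}

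\title{Radial Cones of Odd-Cut Polyhedra\\Cannot Be Approximated Within Any Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Walter and Weltge proved that the radial cones of the odd-cut polyhedron of $K_n$ have extension complexity $2^{\Omega(n)}$.
Known results on the matching polytope extend this bound to approximations within a fixed factor.

We remove all restrictions on the factor.
Every relaxation of the odd-cut polyhedron that achieves some finite approximation ratio, even if only for the objectives minimized at one given vertex, has extension complexity $2^{\Omega(n)}$.
This is optimal up to the constant in the exponent.

The underlying result is that the matrix with entries $|M\cap\delta(S)|-\eps$, indexed by perfect matchings $M$ and odd sets $S$, has nonnegative rank $2^{\Omega(n)}$ uniformly for all $\eps\in(0,1]$.
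This answers a question of Hrube\v{s} and of de Oliveira Oliveira and Pudl\'ak.
It also shows that monotone circuits for perfect matching in general graphs have size $2^{\Omega(n)}$.
\end{abstract}

{\small\textbf{Keywords --- } radial cones; extension complexity; odd-cut polyhedron; nonnegative rank}

\section{Introduction}

Many polyhedra with exponentially many facets are linear images of polyhedra with few facets.
The \emph{extension complexity} $\xc(P)$ is the least number of facets of a polyhedron that has $P$ as a linear image.
Rothvo\ss~\cite{Rothvoss} showed that it is $2^{\Omega(n)}$ for the perfect-matching polytope of the complete graph $K_n=(V_n,E_n)$.

One may hope for smaller formulations by asking for less.
A first option is to describe $P$ only near a vertex $v$, that is, to describe the \emph{radial cone} $K_P(v)$ given by the constraints that are tight at $v$.
This works for matchings, as Ventura \& Eisenbrand~\cite{VE} showed.
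It fails for the odd-cut polyhedron, whose radial cones have extension complexity $2^{\Omega(n)}$ by the theorem of Walter \& Weltge~\cite{WW}.

A second option is to approximate.
For odd cuts, approximation within a factor $1/\eps$ is governed by the matrix
\[
  A_{n,\eps}(S,M):=|M\cap\delta(S)|-\eps ,
\]
where $S\subseteq V_n$ is odd and $M$ is a perfect matching.
Braun \& Pokutta~\cite{BP} proved that its nonnegative rank is $2^{\Omega(n)}$ for every fixed $\eps>0$; see also~\cite{CWZ,Sinha}.
Part~\cite{Part} extracts from their work a bound of $2^{n^{\Omega(1)}}$ for $\eps\ge c_0\log\log n/\log n$.
A recent preprint of OpenAI~\cite{OpenAI} proves that even the positive semidefinite rank is $2^{\Omega(n)}$ for every fixed $\eps>0$.
These arguments incur an additive error that $\eps$ has to exceed.
They leave open whether a small linear program can achieve some very large but finite ratio.
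In fact, finding an explicit monotone problem for which this is impossible was posed as an open problem in~\cite[Open Problem~3]{Hrubes} and~\cite[Open Problem~1]{OP}; see~\cite{Part} for a recent account.

\paragraph{Our results.}
\begin{enumerate}[leftmargin=1.5em]
\item We show that the two options do not help even when they are combined and the factor is arbitrary.
\begin{theorem}\label{thm:intro}
There is a constant $c>0$ such that the following holds for all sufficiently large even $n$.
Let $P$ be the odd-cut polyhedron of $K_n$, let $v$ be a vertex of $P$, and let $0<\eps\le1$.
Then every polyhedron $Q$ with $P\subseteq Q\subseteq\eps\cdot K_P(v)$ satisfies $\xc(Q)\ge2^{cn}$.
\end{theorem}
Neither $c$ nor the threshold for $n$ depends on $\eps$.
The choice $\eps=1$ and $Q=K_P(v)$ gives the bound of~\cite{WW}.
Since $\xc(P)\le2^{O(n)}$, only the constant $c$ can be improved.

\item We obtain the same conclusion for $T$-cut polyhedra, and corresponding global statements for $T$-join polyhedra and the perfect-matching polytope.
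All of them follow from a lower bound on the nonnegative rank of $A_{n,\eps}$ that is uniform in $\eps$.
This bound settles the open problem mentioned above.

\item As a by-product, monotone circuits and monotone real span programs for perfect matching have size $2^{\Omega(n)}$, already on a host graph with $O(n)$ edges.
The previous bound for circuits is $2^{\Omega(\sqrt n)}$, due to Rao~\cite{Rao} and improving on~\cite{CGRSS}.
That bound also holds for bipartite graphs, whereas ours does not.
\end{enumerate}
All our results concern linear extensions.
We have not been able to prove the semidefinite analogue for arbitrary $\eps$.

\paragraph{Outline.}
Section~\ref{sec:overview} states the rank bound and describes its proof.
In Section~\ref{sec:parity} we encode an inconsistent parity system by matchings and odd sets.
Sections~\ref{sec:blowup} and~\ref{sec:juntas} simplify a hypothetical small factorization until it contradicts a property of that system.
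The main results are derived in Section~\ref{sec:main}, and the consequences for monotone computation in the appendix.

\section{Overview}\label{sec:overview}

Let $T\subseteq V_n$ have even cardinality.
A \emph{$T$-join} is an edge set whose nodes of odd degree are exactly those in $T$.
A \emph{$T$-cut} is a cut $\delta(S)$ with $|S\cap T|$ odd.
We write $\Pjoin$ and $\Pcut$ for the convex hulls of their characteristic vectors plus $\R_+^{E_n}$.
The \emph{odd-cut polyhedron} is $\Pcut$ for $T=V_n$.
With $x(F):=\sum_{e\in F}x_e$, the inequality $x(J)\ge1$ is valid for $\Pcut$ for every $T$-join $J$.

The \emph{nonnegative rank} $\rk_+$ of a matrix is the least number of nonnegative rank-one matrices that sum to it.
We use the following standard consequence of Farkas' lemma.

\begin{proposition}[\cite{Yannakakis}, see also~\cite{BFPS}]\label{prop:yan}
Let $Q$ be a polyhedron, let $x_i\in Q$ be finitely many points, and let $\langle a_j,x\rangle\ge b_j$ be finitely many inequalities valid for $Q$.
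Then the matrix $(\langle a_j,x_i\rangle-b_j)_{i,j}$ has nonnegative rank at most $\xc(Q)+1$.
\end{proposition}

Most of the paper is devoted to the next statement.

\begin{theorem}\label{thm:rank}
There are constants $c,\Delta_0>0$ such that for every sufficiently large even $n$ there is a graph $G_n$ on $V_n$ of maximum degree at most $\Delta_0$ with the following property.
For all $\eps\in(0,1]$, the submatrix of $A_{n,\eps}$ given by the perfect matchings of $G_n$ has nonnegative rank at least $2^{cn}$.
\end{theorem}

\paragraph{Conical juntas.}
Let $\Sigma$ be a finite set.
A \emph{pattern} is a vector $\rho\in(\Sigma\cup\{*\})^m$, and $|\rho|$ is the number of its entries other than $*$.
The function $\one_\rho$ indicates the points of $\Sigma^m$ that agree with $\rho$ in these entries.
A \emph{conical $k$-junta} is a nonnegative combination of functions $\one_\rho$ with $|\rho|\le k$.

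\paragraph{Plan of the proof.}
Given a small nonnegative factorization, we average the factors belonging to the matchings three times.
\begin{enumerate}[label=(\arabic*)]
\item A weighted average makes every factor \emph{flat}: on certain product sets, its maximum is not much larger than its mean (Proposition~\ref{prop:flat}).
\item A second average turns flat functions into conical juntas, up to a tiny \emph{relative} error (Proposition~\ref{prop:junta}).
\item A signed average, found by a dimension count, makes the error terms exactly of low degree. A functional associated with the parity system then gives a contradiction (Proposition~\ref{prop:exact}).
\end{enumerate}
No step compares the magnitudes of two different factors, and so the value of $\eps$ never enters.

\paragraph{Sources.}
Approximating factors by conical juntas is the approach of~\cite{CLRS,GLMWZ,KMR}.
The functional is Grigoriev's~\cite{Grigoriev}.
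The closest earlier work is~\cite{OpenAI}, which also realizes a parity system by cells with terminals and internal matching edges.
Lemma~\ref{lem:decomp} is a scalar counterpart of its smoothing theorem.
Lemma~\ref{lem:scale} is a form of matrix scaling~\cite{Sinkhorn}, and the resampling in Lemma~\ref{lem:resample} resembles the planting proof of the spread lemma~\cite{MNSZ}.
The dimension count is inspired by Razborov's rank method as used in~\cite{PR,dRMNPRV}.

\paragraph{Conventions.}
Throughout, $m$ is a sufficiently large even integer, and constants do not depend on $m$.
Expectations over finite sets are uniform unless stated otherwise.
Entropy $\Ent$ and relative entropy are taken with natural logarithms.

\section{Parity systems and matchings}\label{sec:parity}

Fix a cubic graph $\Gamma$ on $[m]$ with $|\delta(W)|\ge|W|/6$ whenever $|W|\le m/2$; such graphs exist by~\cite{Bollobas}.
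Fix an edge $e_0=\{i_0,i_1\}$ that lies on a cycle, and number the edges at each node by $1,2,3$.
For $\tau\in\{0,1,2,3\}$ and $\nu\in\{1,2,3\}$, let $\bit_\nu(\tau):=0$ if $\tau\in\{0,\nu\}$ and $\bit_\nu(\tau):=1$ otherwise.
Thus the four values of $\tau$ correspond to the triples $000,011,101,110$ of even weight.

An assignment $\tau\in\{0,1,2,3\}^m$ places $\bit_\nu(\tau_i)$ on the end at $i$ of the $\nu$-th edge at $i$.
For every edge other than $e_0$ we impose the constraint that its two bits agree.
Two further constraints require that $e_0$ carries $0$ at $i_0$ and $1$ at $i_1$.
Let $\viol(\tau)$ be the number of violated constraints.
It is always odd, but this cannot be detected locally.

\begin{lemma}[cf.~\cite{Grigoriev}]\label{lem:parity}
There is a constant $\gamma>0$ such that, for $k:=\lceil\gamma m\rceil$, some linear functional $\pE$ on the functions $\{0,1,2,3\}^m\to\R$ satisfies
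\begin{enumerate}[label=(\roman*)]
\item $\pE[1]=1$,
\item $\pE[g]\ge0$ if $g\ge0$ depends on at most $11k$ coordinates,
\item $\pE[g\cdot\viol]=0$ if $g$ depends on at most $10k$ coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $F$ of constraints, let $\chi_F(\tau)$ be $-1$ raised to the number of violated constraints in $F$.
Up to sign, $\chi_F$ is a product of one factor per node.
The factor of $i$ is constant if $F$ contains none or all of the three constraints at $i$, and has mean zero otherwise.
Put $\pE[g]:=\sum_{|F|\le m/2}\E[\chi_Fg]$.

Let $I\subseteq[m]$ with $|I|\le11k$, and let $\mathcal F_I$ consist of all $F$ with $|F|\le m/2$ for which $\chi_F$ depends only on the coordinates in $I$.
For $F\in\mathcal F_I$, let $W$ be the set of nodes whose three constraints all belong to $F$.
Then $|W|\le m/3$, and every edge leaving $W$, except possibly $e_0$, ends in $I$.
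Hence $|W|\le6(3|I|+1)$ and $|F|\le3(|W|+|I|)\le m/4$ if $\gamma$ is small.
So $\mathcal F_I$ is closed under symmetric differences.
Moreover, $\mathcal F_\emptyset=\{\emptyset\}$ because $\Gamma-e_0$ is connected, which gives~(i).

If $g$ depends only on $I$, then $\pE[g]=\E[g\sum_{F\in\mathcal F_I}\chi_F]$.
The inner sum is $|\mathcal F_I|$ where all these $\chi_F$ equal $1$, and $0$ elsewhere.
This gives~(ii).
In particular, the sum vanishes wherever a constraint with all its nodes in $I$ is violated.
Applying this to each constraint separately gives~(iii).
\end{proof}

\paragraph{Two encodings.}
Fix a constant integer $N$ with $N^\gamma\ge2^{12}$, so that
\begin{equation}\label{eq:N}
  N^k\ge2^{12m},
\end{equation}
and let $\Sigma:=[N]^3$.
For $h\in\Sigma$, let $B_{h,0}:=\{h\}$.
For $\tau\in\{1,2,3\}$, let $B_{h,\tau}$ be the set of points that differ from $h$ exactly in coordinate $\tau$.

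Next, fix a prime $p$ and disjoint sets $D_s\subseteq\Z_p$ ($s\in\Sigma$) of a common size $\kappa$ such that
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} distinct ordered pairs of distinct elements of $\bigcup_sD_s$ have distinct differences,
\item\label{D2} $\bigl|\avg_{d\in D_s}\exp(2\pi\mathrm{i}\,\xi d/p)\bigr|\le\lambda:=N^{-11}/2$ for all $s$ and all $\xi\in\Z_p\setminus\{0\}$.
\end{enumerate}
For large $p$ and $\kappa=\lceil p^{1/5}\rceil$, independent uniform elements will do.
Indeed, a repeated element or a repeated difference occurs with probability $O(\kappa^4/p)$, and~\ref{D2} follows from Hoeffding's inequality and a union bound.
Put $X:=\Z_p$ and $F_{a,s}:=a+D_s$ for $a\in X$.
For vectors of length $m$, the symbols $F_{a,s}\subseteq X^m$ and $B_{h,\tau}\subseteq\Sigma^m$ denote the corresponding Cartesian products.

Let $Y:=X\times\Sigma$.
We call $x\in X$ and $y=(a,h)\in Y$ \emph{compatible with outcome $\tau$} if $x\in F_{a,s}$ for some $s\in B_{h,\tau}$.
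Both $s$ and $\tau$ are then unique.

\begin{lemma}\label{lem:cell}
There is a finite set $R$ with the following data: for each $y\in Y$ a subset $R_y$ of even size, and for each $x\in X$ three distinct \emph{terminals} $r_{x,1},r_{x,2},r_{x,3}\in R$ and a perfect matching $M_x$ on the other elements of $R$.
Whenever $x$ and $y$ are compatible with outcome $\tau$, no edge of $M_x$ leaves $R_y$, and $r_{x,\nu}\in R_y$ if and only if $\bit_\nu(\tau)=1$.
\end{lemma}

\begin{proof}
Let $Y_x$ be the set of all $y$ compatible with $x$, and let $Y_{x,\nu}\subseteq Y_x$ consist of those whose outcome has $\bit_\nu=1$.
For $Z\subseteq Y_x$, let $t_x(Z)$ be the parity of $|\{\nu:Z\subseteq Y_{x,\nu}\}|$.
Then $t_x(Z)=1$ exactly if $Z$ is empty or the outcomes on $Z$ form a two-element subset of $\{1,2,3\}$.

We claim that $t_x(Z)=t_{x'}(Z)$ for $Z\subseteq Y_x\cap Y_{x'}$.
Assume that $x\ne x'$, $Z\neq\emptyset$ and $t_x(Z)=1$.
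By~\ref{D1}, all elements of $Z$ have the same first component $a$.
Let $x\in F_{a,s}$ and $x'\in F_{a,s'}$.
If $s=s'$, the outcomes for $x$ and $x'$ coincide.
Otherwise, take $(a,h),(a,h')\in Z$ with different outcomes for $x$.
Then $s,h,h'$ are three corners of an axis-parallel rectangle in $[N]^3$.
The only points within Hamming distance one of both $h$ and $h'$ are $s$ and the fourth corner, so $s'$ is the fourth corner.
By the same argument, $Z=\{(a,h),(a,h')\}$.
The two outcomes for $x'$ are those for $x$, interchanged, and the claim follows.

Define $t(Z):=t_x(Z)$ if $Z\subseteq Y_x$ for some $x$, and $t(Z):=0$ otherwise.
The inclusion matrix of the subsets of a finite set is invertible modulo $2$.
Hence there is a family of subsets of $Y$ in which, for every $Z$, the number of members containing $Z$ has parity $t(Z)$.
Let $R$ be this family together with four additional copies of every subset of $Y$.
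Let $R_y$ consist of the members containing $y$; its size has parity $t(\{y\})=0$.

Fix $x$, and compare the multiset of traces of the members of $R$ on $Y_x$ with the multiset $\{Y_{x,1},Y_{x,2},Y_{x,3}\}$.
Modulo $2$, every $Z\subseteq Y_x$ is contained in equally many members of both.
By invertibility again, all multiplicities agree modulo $2$.
Every trace occurs at least four times.
So we can choose distinct $r_{x,\nu}$ with traces $Y_{x,\nu}$ and pair up the remaining members so that partners have equal traces.
\end{proof}

\paragraph{The graph $H$.}
Let $V:=([m]\times R)\cup\{o_0,o_1\}$.
For $x\in X^m$ we define a perfect matching $z(x)$ on $V$.
In the \emph{cell} $\{i\}\times R$ it uses $M_{x_i}$, and the $\nu$-th terminal of $x_i$ is associated with the $\nu$-th edge at $i$.
For each edge of $\Gamma$ other than $e_0$, its two terminals are matched to each other.
The terminals of $e_0$ at $i_0$ and $i_1$ are matched to $o_0$ and $o_1$, respectively.
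For $y\in Y^m$, the set $S(y):=\{o_1\}\cup\bigcup_i(\{i\}\times R_{y_i})$ is odd.
By Lemma~\ref{lem:cell},
\begin{equation}\label{eq:viol}
  |z(x)\cap\delta(S(a,h))|=\viol(\tau)\qquad\text{whenever } x\in F_{a,s}\text{ and }s\in B_{h,\tau}.
\end{equation}
Let $H$ be the union of all matchings $z(x)$.
With the constant $\Delta:=4|R|$, it has at most $\Delta m$ nodes, and all degrees lie between $1$ and $\Delta$.

\section{Blow-ups}\label{sec:blowup}

Let $L$ be a large constant, to be fixed in Lemma~\ref{lem:resample}.
Replace each node $v$ of $H$ by a set $C_v$ of $L\deg(v)$ nodes, and each edge by a complete bipartite graph.
Call the result $G$.

The \emph{slots} of $v$ are the pairs $(e,\ell)$ with $e\in\delta(v)$ and $\ell\in[L]$.
A \emph{labelling} $\pi$ consists of a bijection $\pi_v$ from the slots of $v$ to $C_v$, for each $v$.
It defines the perfect matching $M(\pi)$ of $G$ with edges $\{\pi_v(e,\ell),\pi_{v'}(e,\ell)\}$, where $e=\{v,v'\}$ and $\ell\in[L]$.
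Let $\cM$ be the set of these matchings.
For a \emph{transversal} $u\in\prod_vC_v$ and a perfect matching $z$ of $H$, put
\[
  \cM(u,z):=\bigl\{M\in\cM:\{u_v,u_{v'}\}\in M\text{ for all }\{v,v'\}\in z\bigr\}.
\]
The labellings that produce a given $M$ correspond to the orderings of its $L$ edges above each edge of $H$.
This gives the following fact.
\begin{itemize}
\item[$(\ast)$] Fix an index $\ell_e$ for each $e\in z$.
If $\pi$ is uniform subject to $\pi_v(e,\ell_e)=u_v$ for all $v\in e\in z$, then $M(\pi)$ is uniform on $\cM(u,z)$.
\end{itemize}

We first reweight the matchings to get a crude bound on the concentration of given functions.

\begin{lemma}\label{lem:scale}
Let $r\le2^m$ and $f_0,\dots,f_{r-1}:\cM\to\R_{>0}$.
There is $\beta:\cM\to\R_{>0}$ such that each $f=\beta f_j$ satisfies
\begin{equation}\label{eq:crude}
  \max_{\cM(u,z)}f\le\Theta\avg_{\cM(u,z)}f\quad\text{for all }u,z,\qquad\text{where }\Theta:=2^{m+1}(\Delta L)^{3\Delta m}.
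\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_1,\dots,\phi_K$ be the products of an $f_j$ with the indicator of a set $\cM(u,z)$.
Then $K\le2^m(\Delta L)^{2\Delta m}$, and each support has density at least $\mu:=(\Delta L)^{-\Delta m}$ in $\cM$.
Minimize
\[
  \sum_{i=1}^K\ln\E[\beta\phi_i]-\frac{2K}{\mu}\,\E[\ln\beta]\qquad\text{over }\beta\in(0,1]^{\cM}.
\]
By Jensen's inequality on the support of $\phi_i$, the $i$-th summand is at least $\E[\ln\beta]/\mu$ plus a term independent of $\beta$.
So the objective tends to infinity when an entry of $\beta$ tends to zero, and a minimizer exists.
There, the derivative with respect to each $\ln\beta(M)$ is nonpositive.
This means $\sum_i\beta(M)\phi_i(M)/\E[\beta\phi_i]\le2K/\mu\le\Theta$.
Finally, $\E[\beta\phi_i]$ is at most the average of $\beta\phi_i$ over its support.
\end{proof}

The factor $\Theta$ is much too large for our purposes.
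The next lemma yields an absolute constant per coordinate.
Consider a partition of $V$ into $m'\le m$ nonempty blocks $V_b$, and for each block a list $z_b^1,\dots,z_b^\kappa$ of perfect matchings of $H[V_b]$, possibly with repetitions.
For $i\in[\kappa]^{m'}$ let $z^i:=\bigcup_bz_b^{i_b}$.
Put $\zeta:=8p^2$.

\begin{lemma}\label{lem:resample}
If the constant $L$ is large enough, the following holds for all such blocks and lists and every $f:\cM\to\R_{>0}$ satisfying~\eqref{eq:crude}.
Let
\[
  q(u):=\avg_{\cM(u,z^{(1,\dots,1)})}f\qquad\text{and}\qquad\bar q(u):=\avg_{i\in[\kappa]^{m'}}\ \avg_{\cM(u,z^i)}f .
\]
Then the set $\cB$ of transversals with $q(u)>16^m\bar q(u)$ has density less than $\zeta^{-m}$.
\end{lemma}

\begin{proof}
Suppose that $\cB$ has density $\mu\ge\zeta^{-m}$.
Fix constants $\theta>0$ and $t\in\mathbb N$ with $\kappa^\theta\le2$ and $t^\theta\ge2\zeta$.
We write $f(\pi)$ for $f(M(\pi))$.

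A labelling $\pi$ determines for each block $b$ a list $\xi_b$ of $\kappa t$ distinct elements of $\prod_{v\in V_b}C_v$.
Its entry at position $\ell\in[\kappa t]$ is $(\pi_v(e_v,\ell))_{v\in V_b}$, where $e_v$ is the edge of $z_b^{\lceil\ell/t\rceil}$ at $v$.
A vector $\bl\in[\kappa t]^{m'}$ selects one entry from each list and hence a transversal $\xi(\bl)$.
For fixed $u$, the events $\xi(\bl)=u$ are disjoint, and each consists of the same number $Z$ of labellings.
By $(\ast)$, the sum of $f$ over their union is $Zt^{m'}q(u)$ if $\bl$ ranges over $[t]^{m'}$.
It is $Z(\kappa t)^{m'}\bar q(u)$ if $\bl$ ranges over $[\kappa t]^{m'}$.

\emph{Step 1: resampling.}
Choose $u\in\cB$ and $\bl^*\in[t]^{m'}$ uniformly and independently.
Then choose $\pi$ subject to $\xi(\bl^*)=u$, with probability proportional to $f$.
Let $\omega$ record the entries of each list without their order.
Given $\pi$, draw $u'$ from the conditional law of $u$ given $\omega$.
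Then $u'$ is also uniform on $\cB$, and $u'=\xi(\bl)$ for some $\bl\in[\kappa t]^{m'}$.

A random labelling supported on a set $\mathcal A$ satisfies $\E\ln f(\pi)+\Ent(\pi)\le\ln\sum_{\mathcal A}f$, with equality if its law on $\mathcal A$ is proportional to $f$.
Therefore
\begin{align*}
  \E\ln\bigl(Zt^{m'}q(u)\bigr)&=\E\ln f(\pi)+\Ent(\pi\mid u),\\
  \E\ln\bigl(Z(\kappa t)^{m'}\bar q(u')\bigr)&\ge\E\ln f(\pi)+\Ent(\pi\mid u').
\end{align*}
Since $u$ and $u'$ have the same law and $\Ent(u'\mid\pi)=\Ent(u\mid\omega)$, subtraction gives
\begin{equation}\label{eq:gibbs}
  \E\ln\frac{q(u)}{\bar q(u)}\le m'\ln\kappa+\Ent(u\mid\pi)-\Ent(u\mid\omega).
\end{equation}

\emph{Step 2: the other entries are almost uniform.}
Define the \emph{ideal law} of $(\bl^*,\xi)$ by choosing $\bl^*$ and $u=\xi(\bl^*)$ as before, and all other entries independently and uniformly.
Let $d$ be the relative entropy of the actual law with respect to the ideal one.
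We claim that $d\le m\ln2$ for large $L$.

Condition on $u$ and $\bl^*$.
The other entries are the values of $\pi$ on a set $G_0$ of slots, with $g:=\kappa t-1$ slots at each node.
Let $\nu:=\lfloor\sqrt L\rfloor$, where $L$ is so large that $\nu\kappa t<L$.
For $0<j<\nu$, obtain $G_j$ from $G_0$ by adding $j\kappa t$ to all indices.
Exchanging $G_0$ and $G_j$ moves slots at both ends of an edge simultaneously, so it preserves $M(\pi)$.
It also fixes the slots that define $\xi(\bl^*)$.
Hence the restrictions $\pi|_{G_j}$ all have the same law.
By~\eqref{eq:crude} and $(\ast)$, each joint value of these $\nu$ restrictions has probability at most $\Theta\prod_v(|C_v|-\nu\kappa t)^{-\nu g}$.
Subadditivity of entropy yields
\[
  \Ent(\pi|_{G_0}\mid u,\bl^*)\ge g\sum_v\ln(|C_v|-\nu\kappa t)-\frac{\ln\Theta}{\nu},
\]
and thus
\[
  d=g\sum_v\ln|C_v|-\Ent(\pi|_{G_0}\mid u,\bl^*)\le g\Delta m\ln\frac{L}{L-\nu\kappa t}+\frac{\ln\Theta}{\nu}.
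\]
Divided by $m$, the right-hand side tends to zero as $L\to\infty$, uniformly in $m$.
This proves the claim.

\emph{Step 3: counting.}
Let $A$ and $A_1$ be the numbers of vectors $\bl$ with $\xi(\bl)\in\cB$ in $[\kappa t]^{m'}$ and in $[t]^{m'}$, respectively.
Clearly $\Ent(u\mid\pi)\le\E\ln A_1$.
Under the ideal law, given an $\omega$ without repeated entries, $u$ is uniform on its $A$ possible values.
By data processing and the chain rule, $\Ent(u\mid\omega)\ge\E\ln A-d$.
Writing $\E^*$ for the ideal expectation, the variational formula for relative entropy now gives
\begin{equation}\label{eq:dv}
  \Ent(u\mid\pi)-\Ent(u\mid\omega)\le d+\E\ln(A_1/A)\le2d+\ln\E^*[A_1/A].
\end{equation}

Write $A_1=A_1'+A_1''$, where $A_1'$ counts the vectors that agree with $\bl^*$ in at most $\theta m$ blocks.
Randomly permuting the positions other than $\ell_b^*$ in each list preserves the ideal law and $A$.
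It moves a vector with $j$ agreements into $[t]^{m'}$ with probability at most $\kappa^{j-m'}$.
Hence $\E^*[A_1'/A]\le\kappa^{\theta m-m'}\le2^m\kappa^{-m'}$.

Next, $A_1''\le2^mt^{m'-\theta m}\le\mu t^{m'}$.
The ideal law of $A$ does not change if $\bl^*$ is drawn from $[\kappa t]^{m'}$ instead.
In that case $\xi$ has density $A/(\mu(\kappa t)^{m'})$ with respect to independent uniform entries.
So $\E^*[1/A]\le1/(\mu(\kappa t)^{m'})$ and $\E^*[A_1''/A]\le\kappa^{-m'}$.

Altogether $\E^*[A_1/A]\le4^m\kappa^{-m'}$.
With~\eqref{eq:gibbs}, \eqref{eq:dv} and $d\le m\ln2$ we obtain $\E\ln(q(u)/\bar q(u))\le m\ln16$.
This contradicts the definition of $\cB$.
\end{proof}

We call $q:X^m\to\R_{>0}$ \emph{flat} if $\max_{F_{a,s}}q\le2^{16m}\avg_{F_{a,s}}q$ for all $a\in X^m$ and $s\in\Sigma^m$.

\begin{proposition}\label{prop:flat}
Let $r\le2^m$ and $f_0,\dots,f_{r-1}:\cM\to\R_{>0}$.
There are $\beta:\cM\to\R_{>0}$ and a transversal $u$ such that all functions $q_j(x):=\avg_{\cM(u,z(x))}\beta f_j$ are flat.
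\end{proposition}

\begin{proof}
Take $\beta$ from Lemma~\ref{lem:scale}, and partition $[m]$ into four stable sets of $\Gamma$.
Consider one of these sets $I$, an index $j$, and a point $x\in F_{a,s}$.
For $i\in I$, form a block from the cell of $i$ and the three partners of its terminals in $z(x)$.
These blocks are disjoint since $I$ is stable.
Letting $x_i$ range over $F_{a_i,s_i}$ yields a list of $\kappa$ perfect matchings of the block, which we start with the given $x_i$.
The remaining nodes form one more block, whose list repeats the restriction of $z(x)$.

By Lemma~\ref{lem:resample}, all but a fraction less than $\zeta^{-m}$ of the transversals satisfy
\[
  q_j(x)\le16^m\avg\{q_j(x'):x'\in F_{a,s},\ x'_i=x_i\text{ for }i\notin I\}.
\]
As $a$ and $x$ determine $s$, there are at most $4\cdot2^mp^{2m}\le\zeta^m$ such inequalities.
So some $u$ satisfies all of them.
Applying them for the four stable sets in turn proves flatness.
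\end{proof}

\section{Conical juntas}\label{sec:juntas}

We now average over the sets $F_{a,s}$.
Put $\Lambda:=N^{16}$, so that $4|\Sigma|^2\lambda^2\Lambda=1$.

\begin{lemma}\label{lem:decomp}
For every $f:X^m\to\R_+$ there are numbers $c_{a,\rho}\ge0$, indexed by $a\in X^m$ and patterns $\rho$, such that
\[
  \avg_{F_{a,s}}f=\sum_\rho c_{a,\rho}\one_\rho(s)\quad\text{for all }a,s,
  \qquad\text{and}\qquad
  \E_a\sum_\rho\Lambda^{|\rho|}c_{a,\rho}^2\le\E[f^2].
\]
\end{lemma}

\begin{proof}
We use induction on the number of coordinates.
For one coordinate, let $f_{a,s}:=\avg_{F_{a,s}}f$.
By~\ref{D2} and Parseval's identity, $\E_a(f_{a,s}-\E f)^2\le\lambda^2\operatorname{Var}f$.
Set
\[
  c_{a,*}:=\min\{\E f,\ \min_sf_{a,s}\}\qquad\text{and}\qquad c_{a,s}:=f_{a,s}-c_{a,*}.
\]
Then $0\le c_{a,s}\le2\max_{s'}|f_{a,s'}-\E f|$, and hence
\[
  \E_a\Bigl[c_{a,*}^2+\Lambda\sum_sc_{a,s}^2\Bigr]\le(\E f)^2+4|\Sigma|^2\lambda^2\Lambda\operatorname{Var}f=\E[f^2].
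\]
In general, apply this to the first coordinate, separately for each value of the other coordinates.
For every $a_1$, the resulting coefficients are $|\Sigma|+1$ nonnegative functions on $X^{m-1}$.
Applying the induction hypothesis to each of them gives both assertions.
\end{proof}

For flat functions, this additive estimate turns into a relative one.

\begin{proposition}\label{prop:junta}
Let $r\le2^m$ and let $q_0,\dots,q_{r-1}$ be flat.
There is $a\in X^m$ such that each function $w_j(s):=\avg_{F_{a,s}}q_j$ satisfies
\begin{equation}\label{eq:relative}
  \tilde w_j\le w_j\le(1+N^{-6k})\,\tilde w_j\qquad\text{for some conical $k$-junta }\tilde w_j .
\end{equation}
\end{proposition}

\begin{proof}
For $\ell\in\Z$, let $f_{j,\ell}$ equal $2^{-\ell}q_j$ where $2^{\ell-1}<q_j\le2^\ell$, and zero elsewhere.
Then $q_j=\sum_\ell2^\ell f_{j,\ell}$ and $\sum_{j,\ell}\E[f_{j,\ell}^2]\le2^m$.
Apply Lemma~\ref{lem:decomp} to every $f_{j,\ell}$.
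For some $a$, the coefficients satisfy $\sum_{j,\ell,\rho}\Lambda^{|\rho|}(c^{j,\ell}_{a,\rho})^2\le2^m$.
In particular, those with $|\rho|>k$ are at most $2^{m/2}N^{-8k}$.

We have $w_j=\sum_{\ell,\rho}2^\ell c_{a,\rho}^{j,\ell}\one_\rho$.
Let $\tilde w_j$ be the part of this sum with $|\rho|\le k$, and fix $s$.
Only those $\ell$ for which $f_{j,\ell}$ does not vanish on $F_{a,s}$ contribute at $s$.
By flatness, their values $2^\ell$ sum to at most $4\cdot2^{16m}w_j(s)$.
Exactly $2^m$ patterns agree with $s$.
Using~\eqref{eq:N}, we obtain
\[
  0\le w_j(s)-\tilde w_j(s)\le4\cdot2^{16m}\cdot2^m\cdot2^{m/2}N^{-8k}w_j(s)\le\tfrac12N^{-6k}w_j(s),
\]
which implies~\eqref{eq:relative}.
\end{proof}

Even this error cannot be ignored, because it may be much larger than the term that carries $\eps$.
We therefore choose weights that annihilate its high-degree part exactly.

\begin{proposition}\label{prop:exact}
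Let $r\le2^m$, and let $w_0,\dots,w_{r-1}:\Sigma^m\to\R_{>0}$ satisfy~\eqref{eq:relative}.
Then there is $h\in\Sigma^m$ for which no numbers $g_0>0$ and $g_1,\dots,g_{r-1}\ge0$ satisfy
\begin{equation}\label{eq:identity}
  \viol(\tau)\,w_0(s)=\sum_{j=0}^{r-1}g_jw_j(s)\qquad\text{for all }\tau\in\{0,1,2,3\}^m\text{ and }s\in B_{h,\tau}.
\end{equation}
\end{proposition}

\begin{proof}
Write $w_j=\sum_{|\rho|\le k}c_{j,\rho}\one_\rho\cdot(1+\eta_j)$, with coefficients $c_{j,\rho}\ge0$ and a function $\eta_j$ satisfying $|\eta_j|\le N^{-6k}$.
Let $\|\tau\|$ denote the number of nonzero entries of $\tau$.
Consider a pattern $\rho$ whose fixed coordinates form the set $I$.
It is \emph{visible} from $h$ if for each $i\in I$ there is $\bar\rho_i\in\{0,1,2,3\}$ with $\rho_i\in B_{h_i,\bar\rho_i}$.
We then regard $\bar\rho$ as a pattern over $\{0,1,2,3\}$ with the same fixed coordinates.

\emph{Step 1: choice of $h$ and of the weights.}
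A \emph{box} is a product of $m$ subsets of $\Sigma=[N]^3$, each of which is a point or an axis-parallel line.
Let $\mathcal W\subseteq\R^{\Sigma^m}$ be spanned by the functions $\eta_j\one_\rho\one_C$, where $|\rho|\le k$ and $C$ is a box with at least $9k$ lines.
There are at most $2^mN^{3k}$ such patterns and at most $4^mN^{3m-9k}$ such boxes.
So $\dim\mathcal W\le16^mN^{3m-6k}$.

Let $\Pi_0$ be the orthogonal projection onto the functions on $\Sigma^m=[N]^{3m}$ that sum to zero along every axis-parallel line.
It is a tensor power of the projection onto the zero-sum vectors in $\R^N$.
Hence, if $s$ and $h$ differ in $\ell$ of the $3m$ coordinates,
\begin{equation}\label{eq:proj}
  \Pi_0(s,h)=(-1/N)^\ell(1-1/N)^{3m-\ell}.
\end{equation}
Let $\Pi_1$ be the orthogonal projection onto $\Pi_0\mathcal W$.
Its trace is at most $\dim\mathcal W$.

Fix $\rho_0$ with $c_{0,\rho_0}>0$.
By Lemma~\ref{lem:parity}(i), some assignment to its fixed coordinates has an indicator with positive value under $\pE$.
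We can prescribe $h$ on these coordinates so that $\rho_0$ is visible and $\pE[\one_{\bar\rho_0}]>0$.
This leaves at least $N^{3m-3k}$ choices of $h$, and one of them has $\Pi_1(h,h)\le16^mN^{-3k}$.
Fix this $h$.
By~\eqref{eq:N},
\begin{equation}\label{eq:correction}
  |\Pi_1(s,h)|\le\sqrt{\Pi_1(h,h)}\le16^{-m}N^{-k}\qquad\text{for all }s.
\end{equation}
Put $\psi(s):=\Pi_0(s,h)-\Pi_1(s,h)$.
Then $\psi$ has Euclidean norm at most $1$, sums to zero along all lines, and is orthogonal to $\mathcal W$.
For $w:\Sigma^m\to\R$ define
\[
  \Psi w(\tau):=(-1)^{\|\tau\|}\sum_{s\in B_{h,\tau}}\psi(s)w(s).
\]
If $\rho$ is not visible, then $\Psi$ maps $\one_\rho$ and $\eta_j\one_\rho$ to zero.
So let $\rho$ be visible, with $|\rho|\le k$.

\emph{Step 2: the main terms.}
Since $\psi$ sums to zero along lines, $\Psi\one_\rho$ does not depend on the coordinates left free by $\rho$.
Thus $\Psi\one_\rho=\alpha_\rho\one_{\bar\rho}$ with $\alpha_\rho=(-1)^\ell\psi(s)$.
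Here $s$ arises from $\rho$ by filling in the free coordinates from $h$, and $\ell\le k$ is the Hamming distance between $s$ and $h$ in $[N]^{3m}$.
By~\eqref{eq:proj} and~\eqref{eq:correction},
\[
  \alpha_\rho\ge8^{-m}N^{-k}-16^{-m}N^{-k}\ge\tfrac12\,8^{-m}N^{-k}.
\]

\emph{Step 3: the error terms.}
For $\sigma\in\{0,1,2,3\}^m$, let $C_\sigma$ be the box with factors $B_{h_i,0}\cup B_{h_i,\sigma_i}$.
Let $\phi_\sigma(\tau)$ indicate that $\tau_i=\sigma_i$ whenever $\sigma_i\ne0$.
For $\tau_i\ne0$, the set $B_{h_i,\tau_i}$ is a line with the point $h_i$ removed.
Expanding this in every coordinate gives, for all $w$,
\[
  \Psi w=\sum_\sigma b_\sigma\phi_\sigma,\qquad b_\sigma:=(-1)^{\|\sigma\|}\sum_{s\in C_\sigma}\psi(s)w(s).
\]
Take $w=\eta_j\one_\rho$.
If $\|\sigma\|\ge9k$, then $b_\sigma=0$ because $\psi\perp\mathcal W$.
Otherwise $|b_\sigma|\le N^{-6k}N^{9k/2}$ by the Cauchy--Schwarz inequality.
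So $\sum_\sigma|b_\sigma|\le4^mN^{-3k/2}<\alpha_\rho$ by~\eqref{eq:N}.
Moreover, $\Psi w$ vanishes wherever $\one_{\bar\rho}$ does.
Together with Step~2, this shows
\[
  \Psi\bigl(\one_\rho(1+\eta_j)\bigr)=\one_{\bar\rho}\Bigl(\alpha_\rho+\sum_{\|\sigma\|<9k}b_\sigma\phi_\sigma\Bigr).
\]

\emph{Step 4: conclusion.}
By Lemma~\ref{lem:parity}(ii) we have $0\le\pE[\one_{\bar\rho}\phi_\sigma]\le\pE[\one_{\bar\rho}]$ for $\|\sigma\|<9k$.
So the value of $\pE$ on the last display is at least $(\alpha_\rho-\sum_\sigma|b_\sigma|)\,\pE[\one_{\bar\rho}]$.
This is nonnegative, and positive for $\rho=\rho_0$.
Hence $\pE[\Psi w_j]\ge0$ for all $j$, and $\pE[\Psi w_0]>0$.
Also, $\Psi w_0$ is a sum of functions of at most $10k$ coordinates each, so $\pE[\viol\cdot\Psi w_0]=0$ by Lemma~\ref{lem:parity}(iii).
But~\eqref{eq:identity} would imply $\viol\cdot\Psi w_0=\sum_jg_j\Psi w_j$, and applying $\pE$ would give $0>0$.
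\end{proof}

\section{Radial cones of \texorpdfstring{$T$}{T}-cut polyhedra}\label{sec:main}

We first combine the three averaging steps.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The graph $G$ has an even number of nodes, at most $L\Delta^2m$, and maximum degree at most $L\Delta^2$.
Given $n$, choose the largest even $m$ with $L\Delta^2m\le n$, and obtain $G_n$ from $G$ by adding isolated edges.
It suffices to show that the matrix $|M\cap\delta(S)|-\eps$, for $M\in\cM$ and odd node sets $S$ of $G$, has nonnegative rank at least $2^m$.

Suppose that it equals $\sum_{j=1}^{r-1}g_j(S)f_j(M)$ with nonnegative factors and $r\le2^m$.
Add a small $\eta>0$ to each $f_j$, and put $f_0:=1$ and $g_0:=\eps-\eta\sum_{j\ge1}g_j$.
Then
\begin{equation}\label{eq:fact}
  |M\cap\delta(S)|=\sum_{j=0}^{r-1}g_j(S)f_j(M),
\end{equation}
where all $f_j$ are positive and, if $\eta$ is small enough, so is $g_0$.
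This is the only place where $\eps$ is used.

Choose successively $\beta$, $u$ and $q_j$ by Proposition~\ref{prop:flat}, then $a$ and $w_j$ by Proposition~\ref{prop:junta}, and then $h$ by Proposition~\ref{prop:exact}.
The set $S:=\{u_v:v\in S(a,h)\}$ is odd.
Let $s\in B_{h,\tau}$, $x\in F_{a,s}$ and $M\in\cM(u,z(x))$.
On the nodes of $u$, the matching $M$ is a copy of $z(x)$.
So $|M\cap\delta(S)|=\viol(\tau)$ by~\eqref{eq:viol}.
Multiply~\eqref{eq:fact} by $\beta(M)$, and average first over $M$ and then over $x$.
This gives $\viol(\tau)w_0(s)=\sum_jg_j(S)w_j(s)$ for all $\tau$ and $s\in B_{h,\tau}$, contrary to the choice of $h$.
\end{proof}

For our main result we restrict attention to one shore of the given cut, as in~\cite{WW}.
The relaxation is only required to certify that certain optimal values are not zero.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that the following holds for all $T\subseteq V_n$ of sufficiently large even cardinality and every vertex $v$ of $\Pcut$.
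Let $Q\supseteq\Pcut$ be a polyhedron with $\inf_{x\in Q}x(J)>0$ for every $T$-join $J$ that satisfies $v(J)=1$.
Then $\xc(Q)\ge2^{c|T|}$.
\end{theorem}

\begin{proof}
The vertex $v$ is the characteristic vector of a $T$-cut $\delta(U)$, and we may assume $|U\cap T|\ge|T|/2$.
Pick $t_1\in T\cap U$ and $t_2\in T\setminus U$.
Let $T_1:=(T\cap U)\setminus\{t_1\}$, and fix a perfect matching $M_2$ on $(T\setminus U)\setminus\{t_2\}$.
For every perfect matching $M$ on $T_1$, the set $J_M:=M\cup M_2\cup\{\{t_1,t_2\}\}$ is a $T$-join with $v(J_M)=1$.
As there are finitely many $M$, there is $\eps\in(0,1]$ such that all inequalities $x(J_M)\ge\eps$ are valid for $Q$.

For odd $S\subseteq T_1$, the characteristic vector of $\delta(S)$ lies in $Q$, and its slack in this inequality is $|M\cap\delta(S)|-\eps$.
Proposition~\ref{prop:yan} and Theorem~\ref{thm:rank} yield $\xc(Q)+1\ge\rk_+A_{|T_1|,\eps}\ge2^{\Omega(|T|)}$.
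\end{proof}

Every inequality $x(J)\ge1$ with $v(J)=1$ is valid for the radial cone at $v$.
Hence a polyhedron $Q$ as in Theorem~\ref{thm:intro} satisfies $x(J)\ge\eps$ for all these $J$, and Theorem~\ref{thm:intro} is the case $T=V_n$ of Theorem~\ref{thm:main}.
The dependence on $|T|$ is of the right order, since $\xc(\Pcut)=O(n^22^{|T|})$ by~\cite{WW}.

Exchanging the roles of points and inequalities gives the following statement on the blocker.
It has no local version, because radial cones of $T$-join polyhedra have small extensions~\cite{VE}.

\begin{corollary}
Let $Q\subseteq\R^{E_n}$ be a polyhedron that contains the characteristic vectors of all perfect matchings on $T$ and satisfies $\inf_{x\in Q}x(C)>0$ for every $T$-cut $C$.
Then $\xc(Q)\ge2^{\Omega(|T|)}$.
In particular, this holds whenever $\Pjoin\subseteq Q\subseteq\eps\cdot\Pjoin$ for some $\eps>0$.
\end{corollary}

\begin{proof}
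For some $\eps\in(0,1]$, the inequalities $x(\delta(S))\ge\eps$ with $S\subseteq T$ odd are valid for $Q$.
Their slacks at the perfect matchings on $T$ form $A_{|T|,\eps}$.
Apply Proposition~\ref{prop:yan} and Theorem~\ref{thm:rank}.
\end{proof}

\appendix

\section{Monotone computation}

Let $E$ be the edge set of $G_n$, so that $|E|=O(n)$.
Consider any monotone Boolean function $f$ on the subsets of $E$ that accepts all perfect matchings of $G_n$ and rejects $E\setminus\delta(S)$ for all odd $S$.
The perfect-matching function is an example.
Hrube\v{s}~\cite{Hrubes} associates with $f$ the matrix that counts the elements of an accepted set missing from a rejected set.
It contains the matrix $|M\cap\delta(S)|$.
By Theorem~\ref{thm:rank}, its nonnegative rank is $2^{\Omega(n)}$ after subtracting any $\eps\in(0,1]$ from all entries.
This is the answer to the open problem from the introduction.

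Linear programs are known to simulate the two models below~\cite{Hrubes,OP}; we include the short argument.

\begin{corollary}
Every monotone circuit and every monotone span program over $\R$ that computes such a function $f$ has size $2^{\Omega(n)}$.
\end{corollary}

\begin{proof}
From a device of size $s$ we construct a polyhedron $Q\subseteq\R_+^E$ with $\xc(Q)=O(s+n)$.
It will contain the characteristic vectors of all odd cuts, and no $x\in Q$ will satisfy $x(M)=0$ for a perfect matching $M$.
Since linear functions that are bounded below attain their minimum over $Q$, all inequalities $x(M)\ge\eps$ are then valid for some $\eps\in(0,1]$.
Proposition~\ref{prop:yan} and Theorem~\ref{thm:rank} give the claim.

For a circuit, introduce a variable $y_g$ for each gate $g$.
Require $y_g\le x_e$ if $g$ is the input $e$, $y_g\le y_{g'}+y_{g''}$ if $g=g'\wedge g''$, and $y_g\le\min\{y_{g'},y_{g''}\}$ if $g=g'\vee g''$.
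At the output, require $y_g\ge1$.
The characteristic vector of $\delta(S)$ is feasible with $y_g:=1-g(E\setminus\delta(S))$.
If $x(M)=0$, then by induction $y_g\le0$ for every gate that accepts $M$, which is impossible at the output.

A span program consists of vectors $w_1,\dots,w_s$ labelled by edges $e_1,\dots,e_s$ and a target vector $t$.
It accepts an edge set if the vectors labelled by its edges span $t$.
Let $Q$ consist of all $x\ge0$ for which some vector $y$ satisfies $\langle y,t\rangle=1$ and $|\langle y,w_i\rangle|\le Kx_{e_i}$ for all $i$.
As $E\setminus\delta(S)$ is rejected, $Q$ contains all odd cuts once $K$ is large enough.
If $x(M)=0$, then $y$ is orthogonal to a set of vectors that spans $t$, which is again impossible.
\end{proof}

\end{document}
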